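\documentclass{article}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\title{Invariant volumes for locally free actions of the complex affine group
 and of Borel subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\cF{{\cal F}}
\def\fg{\mathfrak{g}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\so{\mathfrak{so}(n,1)}
\def\bs{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We prove that every locally free holomorphic action of the complex affine
group on a compact complex threefold preserves a volume.
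More generally, for $n\geq 3$ we classify the locally free actions of the
Borel subgroup of $SO_+(n,1)$ whose orbit foliation is transversely conformal
and of codimension at most $n-1$.
\end{abstract}

\section{Introduction}

A non-unimodular Lie group has no lattice, but it can still act locally freely
on a closed manifold. Such actions are scarce when the orbits have small
codimension. Their classification usually starts from an invariant volume,
which forces the dynamics to be hyperbolic.
In this paper we ask when that volume exists automatically.

Let $G$ be a connected Lie group acting on the right on a closed connected
manifold $X$. All actions are $C^\infty$.
The action is {\it locally free} if its isotropy groups are discrete.
The orbits then form a foliation $\cF$. We write $c\geq 1$ for its codimension
and $\nu=TX/T\cF$ for its normal bundle.
The action is {\it transversely conformal} if the linear holonomy of $\cF$ is
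conformal for some metric on $\nu$.
This always holds if $c=1$, and it holds for holomorphic actions of complex
codimension one.
A {\it volume} is a positive density.

Ghys \cite{Gh85} proved that a locally free action of the real affine group on
a closed three-manifold is homogeneous if it preserves a continuous volume.
The need for this hypothesis was decided by Asaoka \cite{As12}, who found
actions with no invariant volume.
Ghys and Verjovsky \cite{GV} classified the locally free holomorphic actions of
the complex affine group $GA_\CC=\CC\rtimes\CC^*$ on compact complex threefolds,
again assuming an invariant continuous volume.
As far as we know, it has remained open whether the assumption is needed in the
complex case. The answer is the opposite of the real one.

\begin{thm}
\label{thm:complex}
Every locally free holomorphic action of $GA_\CC$, or of a covering group of it,
on a compact connected complex threefold preserves a $C^\infty$ volume.
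It is holomorphically conjugate either to the action of the triangular subgroup
on a compact quotient $\Gamma\bs SL(2,\CC)$, or to an affine model as defined
below.
\end{thm}

The group $GA_\CC$ is the case $n=3$ of the Borel subgroup $P$ of $SO_+(n,1)$,
the group of orientation preserving similarities of $\RR^{n-1}$.
The existence of the volume comes from a more general statement.

\begin{thm}
\label{thm:volume}
A transversely conformal locally free action of $G$ of codimension $c$
preserves a $C^\infty$ volume in each of the following cases.
\begin{itemize}
\item[(A)] $G$ is amenable, and its Lie algebra contains an element $Z$ such that
 every eigenvalue of $\ad Z$ has real part less than $\tr(\ad Z)/c$.
\item[(B)] $G$ is a covering group of $P$, $n\geq 3$, and $c=n-1$.
\end{itemize}
\end{thm}

The group $P$ satisfies (A) when $c<n-1$. For $P$ we also identify the action.
Let $G$ be the universal cover of $P$, and put $S=\RR^c\rtimes G$, where $g$
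acts on $\RR^c$ as the scalar $(\det\Ad g)^{-1/c}$.
The group $S\rtimes O(c)$ acts on $S$ on the left, commuting with right
translations by $G$.
If a discrete subgroup $\Gamma$ of it acts freely and cocompactly, we call the
$G$-action on $\Gamma\bs S$ an {\it affine model}.
Examples come from suspensions of suitable toral automorphisms.

\begin{thm}
\label{thm:models}
Let $n\geq 3$ and $c\leq n-1$.
Every transversely conformal locally free action of codimension $c$ of a
covering group of $P$ is $C^\infty$-conjugate to an affine model or to the action
by right translations on a compact quotient $\Gamma\bs Spin_+(n,1)$.
\end{thm}

The rigidity results closest to Theorem \ref{thm:models} assume hyperbolicity.
Ghys \cite{Gh95} classified holomorphic Anosov flows on threefolds, and
Sadovskaya \cite{Sa} and Fang \cite{Fa} studied quasiconformal Anosov flows.
Asaoka \cite{As15} proved that the standard action of $P$ on
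$\Gamma\bs SO_+(n,1)$ is locally rigid for $n\geq 3$.
His perturbations are Anosov but are not assumed to be transversely conformal, so
neither his theorem nor ours contains the other.
Actions of solvable groups in real codimension one are treated in \cite{BB,YT}.
When $c=1$ and $\ad Z$ has a simple zero eigenvalue, all the others having
positive real part, case (A) overlaps with \cite{BB}, and we claim no novelty
there.

Our starting point is the mechanism of \cite{As15}.
The diagonal flow of a $P$-action contracts the horospherical directions by the
exact factor $e^{-t}$. An invariant two-form pairs these directions with the
transverse ones, and so carries information from one side to the other.
In \cite{As15} the two-form comes from a contact structure, obtained by comparing
time with the Jacobian along auxiliary Anosov flows.
We have no Anosov flow to begin with.
Instead we extend the time and Jacobian cocycles to one-forms by pulling back
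along the flow, using only the conformal invariance of the $L^c$ norm of a
one-form in dimension $c$.
If the resulting two-forms do not both vanish, the pairing produces the volume.
If they vanish, the foliation has a transverse similarity structure, which also
leads to a volume.

We close the introduction with two remarks on the hypotheses.
By \cite{As12}, case (B) fails for $n=2$. Our proof breaks down there because a
bounded family in $L^1$ may converge to a singular measure.
Transverse conformality cannot be dropped either.
An automorphism of the three-torus with a non-real contracting eigenvalue gives
an affine model $\Gamma\bs S$ for $GA_\CC$ with $c=1$ and
$\Gamma=\mathbb{Z}^3\rtimes\mathbb{Z}$.
Let $\Gamma$ act on the circle through $\mathbb{Z}$ by a north--south
diffeomorphism. Then $GA_\CC$ acts locally freely on the closed six-manifold
$\Gamma\bs(S\times S^1)$ with no invariant volume.

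\section{Preliminaries}

From now on we fix an action satisfying (A) or (B), and we replace $G$ by its
universal cover. Elements of the Lie algebra $\fg$ are identified with the vector
fields they generate. These fields trivialize $T\cF$.

\subsection{The Borel subgroup}
\label{sec:Borel}

Put $d=n-1$. We have $\so=\fn^-\oplus(\fm\oplus\fa)\oplus\fn$, where
$\fa=\RR Z$, $\fm=\mathfrak{so}(d)$, and $\ad Z$ equals $-1,0,1$ on the three
summands. The Lie algebra of $P$ is $\fm\oplus\fa\oplus\fn$.
When $G$ covers $P$ we always use this $Z$. Then $G=N\rtimes(M\times A)$, where
$N=\RR^d$ and $M$ acts on $N$ by rotations.
We fix an $M$-invariant inner product on $\so$ making the summands orthogonal.

We need two standard facts, valid for $d\geq 2$.
The first describes the first prolongation of $\mathfrak{co}(d)$;
see \cite[Chapter I]{Ko}.
\begin{itemize}
\item[(F1)] If a linear map $B:\fn\to\fm\oplus\fa$ satisfies $[Y,BY']=[Y',BY]$
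 for all $Y,Y'$, then $BY=[W,Y]$ for a unique $W\in\fn^-$.
\item[(F2)] Identify $\fn$ and $\fn^-$ with $\RR^d$ in the usual way. The
 $\fm$-component of $[Y,W]$ is a fixed non-zero multiple of the infinitesimal
 rotation $Y\wedge W$.
\end{itemize}

\subsection{Two leafwise closed forms}

Put $Q=\tr(\ad Z)$. It is positive, since $0$ is an eigenvalue of $\ad Z$.
Let $a_t=\exp(tZ)$ and $\Phi^t(x)=xa_t$.
Define $\delta:G\to\RR$ by $\det\Ad g=e^{Q\delta(g)}$, so that $\delta(a_t)=t$.
The kernel $H$ of $\delta$ is connected and normal, and $G=\{a_t\}H$.
The differential of $\delta$ gives a closed one-form along the leaves, which we
also denote by $\delta$.

Fix a metric on $\nu$ for which the linear holonomy is conformal.
There is a second closed one-form $\theta$ along the leaves, such that the linear
holonomy along a path $\gamma$ multiplies lengths by $\exp\int_\gamma\theta$.
A fixed volume on $\fg$ and the metric on $\nu$ define a volume $\Omega$ on $X$.
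The map $x\mapsto xg$ sends the field $Y$ to $\Ad(g^{-1})Y$, so its Jacobian is
\begin{equation}
\label{eqn:Jacobian}
 \exp\int_x^{xg}(c\theta-Q\delta).
\end{equation}
Here the integral is taken along the image of any path from $e$ to $g$ in $G$.
By change of variables, every section $\xi$ of $\nu^*$ satisfies
\begin{equation}
\label{eqn:norm}
 \|g^*\xi\|_{L^c}=e^{Q\delta(g)/c}\,\|\xi\|_{L^c}.
\end{equation}
This is the basic estimate of the paper.

\subsection{Minimal sets}
\label{sec:minimal}

Every non-empty closed $G$-invariant set contains a minimal set.
Hence {\it an open $G$-invariant set which meets every minimal set is all of $X$}.
We will use this several times.

Let $K$ be a minimal set. Since $G$ is amenable, $K$ carries an invariant
probability measure, whose support is $K$.
Let $T$ be a small transversal. In the coordinates $(x,g)\mapsto xg$ on $T\times G$,
the measure is the product of a measure $m_T$ and a fixed right Haar measure.
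If $h(x)=x\gamma(x)$ is a holonomy map from $T$ to $T'$, then
\begin{equation}
\label{eqn:m}
 h^*m_{T'}=e^{Q\delta(\gamma(x))}\,m_T .
\end{equation}
The measures $m_T$ have no atoms. An atom would give an orbit with a finite
invariant measure, and hence a lattice in the non-unimodular group $G$.

\begin{thm}[Deroin and Kleptsyn \cite{DK}]
\label{thm:DK}
Suppose that a transversely conformal foliation of a closed manifold has no
holonomy invariant transverse measure.
Then every minimal set contains a loop in a leaf whose linear holonomy is a strict
contraction.
\end{thm}

\begin{lemma}
\label{lemma:fixed}
Every minimal set contains a point $x_0$ with a transversal disc $T$ and a holonomy
map $h(x)=x\gamma(x)$ from $T$ into $T$, such that $h(x_0)=x_0$, $\|Dh\|<1$, and
$\delta(\gamma(x_0))<0$.
If $G$ covers $P$, we may assume that $\gamma$ takes values in $MA$.
\end{lemma}
\begin{proof}
An invariant transverse measure, multiplied by the leafwise volume, would give a
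finite measure on $X$ which $\Phi^t$ multiplies by a constant different from one.
So Theorem \ref{thm:DK} applies and gives $x_0$, $T$ and $h$.
Put $g_0=\gamma(x_0)$.
Since $\gamma(h^jx)\to g_0$ exponentially fast, (\ref{eqn:m}) shows that
$m_T(h^jT)$ is comparable to $e^{jQ\delta(g_0)}$.
As $x_0$ is not an atom, $\delta(g_0)<0$.

Suppose that $G$ covers $P$, and write $\gamma(x)=n(x)b(x)$ with $n(x)\in N$ and
$b(x)\in MA$. After shrinking $T$, the maps $\Ad b(x)$ contract $N$ uniformly.
Hence the equation $\zeta(x)=n(x)+\Ad(b(x))\zeta(hx)$ has a $C^\infty$ solution
$\zeta:T\to N$, obtained by iteration.
It satisfies $x\zeta(x)b(x)=h(x)\zeta(hx)$.
So we replace $T$ by a small disc in the transversal $\{x\zeta(x)\}$, and $x_0$ by
$x_0\zeta(x_0)$.
\end{proof}

\begin{lemma}
\label{lemma:smooth}
Let $h:T\to T$ be as above. Let $V$ be a finite-dimensional normed space, and
let $B:T\to GL(V)$ be a $C^\infty$ map with $\|B(x_0)\|\leq 1$.
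\begin{enumerate}
\item If $f$ is a $V$-valued one-form of class $L^c$ on $T$ and $f-B\,h^*f$ is
 $C^\infty$, then $f$ is $C^\infty$.
\item If $u$ is a continuous function on $T$ and $u-u\circ h$ is $C^\infty$, then
 $u$ is $C^\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
All derivatives of $h^j$ tend to zero exponentially fast.
So the products $B_j(x)=B(x)B(hx)\cdots B(h^{j-1}x)$ are bounded in every $C^r$ norm.
Put $w=f-B\,h^*f$. Then
\begin{equation*}
 f=\sum_{i<j}B_i\,(h^i)^*w+B_j\,(h^j)^*f .
\end{equation*}
The series converges in every $C^r$ norm.
Since $h$ is conformal and $\dim T=c$, the $L^c$ norm of $(h^j)^*f$ on $T$ equals
that of $f$ on $h^jT$. This tends to zero, which proves the first assertion.
For the second, put $w=u-u\circ h$. Then $w(x_0)=0$ and
$u=u(x_0)+\sum_{i\geq 0}w\circ h^i$.
\end{proof}

\section{Proofs of the theorems}

\subsection{Extension of leafwise forms}

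Let $\eta$ be one of the leafwise forms $\delta$ and $\theta$.
When $G$ covers $P$, we also allow $\eta$ to be the $\fg$-valued leafwise form
$\omega$ given by $\omega(Y)=Y$.
To treat these together, we let $\Ad$ act trivially on the values of a scalar
form, and we take brackets of such values to be zero.

An {\it extension} of $\eta$ is a one-form $\tilde\eta$ on $X$ which restricts to
$\eta$ on $T\cF$.
Its {\it curvature} $R=d\tilde\eta+\frac12[\tilde\eta,\tilde\eta]$ vanishes on
$T\cF\times T\cF$. So for $Y\in\fg$, the components of the contraction $i_YR$ are
sections of $\nu^*$.
The expression $i_YR$ is affine in $\tilde\eta$, and therefore makes sense as a
distribution when $\tilde\eta$ is only integrable.

\begin{prop}
\label{prop:extension}
The form $\eta$ has a $C^\infty$ extension whose curvature $R$ has the following
properties.
\begin{enumerate}
\item In case (A), $i_YR=0$ for all $Y\in\fg$.
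\item In case (B), $i_YR=0$ for $Y\in\fm\oplus\fa$.
 For $Y\in\fn$, the components of $i_YR$ are $N$-invariant, and if $\eta=\omega$
 then $i_YR$ takes values in $\fm\oplus\fa$.
\end{enumerate}
\end{prop}
\begin{proof}
We first construct an extension of class $L^c$ with these properties.
Take any $C^\infty$ extension $\eta_0$, with curvature $R_0$. Put
\begin{equation*}
 \Psi_t=\Ad(a_{-t})(\Phi^{-t})^*,\qquad
 \eta_t=\eta_0-\int_0^t\Psi_s(i_ZR_0)\,ds .
\end{equation*}
The curvature of $\eta_t$ is $R_t=\Psi_tR_0$.
For scalar forms this is Cartan's formula, and for $\omega$ it holds because
$\eta_t=\Psi_t\eta_0$. Hence
\begin{equation}
\label{eqn:Rt}
 i_YR_t=\Psi_t\bigl(i_{\Ad(a_t)Y}R_0\bigr).
\end{equation}
By (\ref{eqn:norm}), $\Psi_t$ has norm at most $e^{-Qt/c}$ on $L^c$ sections of
$\nu^*$ for $t\geq 0$.
So $\eta_t$ converges in $L^c$ to an extension $\tilde\eta$, and $i_YR_t$ converges
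to $i_YR$ as a distribution.

In case (A) we have $e^{-Qt/c}\|\Ad a_t\|\to 0$, so (\ref{eqn:Rt}) gives $i_YR=0$.

In case (B) we have $Q=c$, and the same argument applies to $Y\in\fm\oplus\fa$.
Let $Y\in\fn$. Then $i_YR_t$ is bounded in $L^c$, and $c\geq 2$, so $i_YR$ belongs
to $L^c$.
If $\eta=\omega$, the $\fn$-component of $i_YR_t$ carries an extra factor $e^{-t}$
and tends to zero.
By (\ref{eqn:norm}), $\pi(g)\xi=e^{-\delta(g)}g^*\xi$ is a strongly continuous
isometric representation of $G$ on $L^c(\nu^*)$.
Since $\Psi_sR_t=R_{t+s}$, each component $\xi$ of $i_YR$ is fixed by all $\pi(a_s)$.
Mautner's argument now gives, for $n\in N$,
\begin{equation*}
 \|\pi(n)\xi-\xi\|=\|\pi(a_{-s}na_s)\xi-\xi\|\longrightarrow 0
 \qquad (s\to+\infty).
\end{equation*}
So $\xi$ is $N$-invariant.

It remains to show that $\tilde\eta$ is $C^\infty$.
For a transversal $T$, pull $\tilde\eta$ back by the local diffeomorphism
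$T\times G\to X$.
Put $\kappa(x,g)=g$ if $\eta=\omega$, and $\kappa(x,g)=\int_x^{xg}\eta$ otherwise.
In the scalar case $\kappa^{-1}d\kappa$ means $d\kappa$. We can write
\begin{equation}
\label{eqn:local}
 \tilde\eta=\kappa^{-1}d\kappa+\Ad(\kappa^{-1})f,\qquad
 i_YR=\Ad(\kappa^{-1})(Yf),
\end{equation}
where $f(x,g)$ is a covector of $T$ at $x$, with the same values as $\eta$.

In case (A), $f$ does not depend on $g$.
In case (B), write $g=nb$ with $n\in N$ and $b\in MA$.
Then $f$ does not depend on $b$.
Its first derivatives in $n$ are affine in $n$, because $i_YR$ is $N$-invariant and
$\Ad n$ is affine in $n$ on $\fm\oplus\fa$.
So $f$ is a polynomial in $n$ of degree at most two.
In both cases the coefficients are locally $L^c$ one-forms on $T$.
In particular, the open set where $\tilde\eta$ is $C^\infty$ is $G$-invariant, and
it suffices to show that it meets every minimal set $K$.

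Take $x_0\in K$, $T$ and $h$ from Lemma \ref{lemma:fixed}, and put
$f_0(x)=f(x,e)$.
Let $h_1(x)=x\gamma_1(x)$ be any holonomy map from an open subset of $T$ into $T$,
and put $k(x)=\kappa(x,\gamma_1(x))$.
Comparing the two expressions (\ref{eqn:local}) gives, for almost every $x$,
\begin{equation}
\label{eqn:change}
 f(x,\gamma_1(x))=\Ad(k)\,h_1^*f_0-dk\,k^{-1}.
\end{equation}
For $h_1=h$ the left side is $f_0(x)$, and $\Ad k(x_0)$ has norm at most one.
So $f_0$ is $C^\infty$ near $x_0$ by Lemma \ref{lemma:smooth}.
This finishes case (A).

In case (B), shrink $T$ so that $f_0$ is $C^\infty$ on $T$.
We claim that the $N$-components of the elements $g$ with $x_0g\in T$ are dense in $N$.
By minimality there is a compact set $C\subset G$ such that $yC$ meets $T$ for every
$y\in K$.
Given $n\in N$ and $s>0$, choose $g'\in C$ with $x_0na_{-s}g'\in T$.
The $N$-component of $na_{-s}g'$ tends to $n$ as $s\to+\infty$, which proves the claim.

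Choose finitely many such elements whose $N$-components determine polynomials of
degree at most two by interpolation.
Each gives a holonomy map $h_1$ defined near $x_0$, and for each of these the right
side of (\ref{eqn:change}) is $C^\infty$.
By interpolation, all coefficients of $f$ are $C^\infty$ near $x_0$.
\end{proof}

We denote the extensions given by the proposition by $\tilde\delta$, $\tilde\theta$
and $\tilde\omega$.

\subsection{The volume from an invariant two-form}

This is the step where the duality of \cite{As15} enters.

\begin{prop}
\label{prop:duality}
Either the action preserves a $C^\infty$ volume, or $\tilde\delta$ and
$\tilde\theta$ are both closed.
\end{prop}
\begin{proof}
Let $\tilde\eta$ be one of the two forms.
Suppose first that $i_Yd\tilde\eta=0$ for all $Y\in\fg$.
Then $d\tilde\eta$ is a holonomy invariant transverse two-form.
On the disc $T$ of Lemma \ref{lemma:fixed} it is invariant under the contraction $h$,
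so it vanishes there.
Thus the interior of its zero set is invariant and meets every minimal set, and
$d\tilde\eta=0$.

Otherwise we are in case (B), and the section $\tau$ of $\fn^*\otimes\nu^*$ given by
$\tau(Y,\cdot)=i_Yd\tilde\eta$ is not identically zero.
By Proposition \ref{prop:extension}, $d\tilde\eta$ is invariant under $MA$, and $\tau$
is invariant under $N$. So $\tau$ is $G$-invariant.
The element $g$ multiplies lengths by $e^{-\delta(g)}$ on $\fn$ and by
$\exp\int\theta$ on $\nu$. Therefore
\begin{equation}
\label{eqn:tau}
 |\tau|(xg)=|\tau|(x)\,\exp\int_x^{xg}(\delta-\theta).
\end{equation}
By (\ref{eqn:Jacobian}), the finite measure $|\tau|^c\,\Omega$ is $G$-invariant.
We have to show that the open invariant set $U=\{\tau\neq 0\}$ is all of $X$.

On $U$, put $\xi=d\log|\tau|+\tilde\theta-\tilde\delta$.
By (\ref{eqn:tau}) this is a section of $\nu^*$.
Since $i_Zd\xi=0$, it is invariant under $\Phi^t$.
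Using (\ref{eqn:tau}) again, we see that the continuous function $|\xi|/|\tau|$ is
multiplied by $e^{-t}$ along the flow.
By Poincar\'e recurrence for $|\tau|^c\,\Omega$, it vanishes.
So $d\log|\tau|=\tilde\delta-\tilde\theta$ is bounded on $U$, and $|\tau|$ cannot tend
to zero at a boundary point of $U$. Hence $U=X$.
\end{proof}

\subsection{The volume from closed extensions}

In this subsection we assume that $\tilde\delta$ and $\tilde\theta$ are closed, and we
construct an invariant volume.
With Proposition \ref{prop:duality}, this proves Theorem \ref{thm:volume}.

The form $\tilde\delta$ defines a foliation transverse to $Z$.
Choose a smooth family of small discs $D(x)\ni x$, transverse to $\cF$ and contained
in the leaves of $\ker\tilde\delta$.
Give $D(x)$ the metric induced from $\nu$, with lengths at $y$ multiplied by
$\exp(-\int_x^y\tilde\theta)$.
Let $D(x,r)$ be the ball of radius $r$ about $x$ in this metric.
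Fix $r_1>0$ so small that the balls $D(x,2r_1)$, for $x$ in a plaque, form a tubular
neighborhood of that plaque.

Consider a path $\gamma$ in a leaf, from $x$ to $x'$.
Since $\tilde\theta$ is closed, its holonomy from $D(x)$ to $D(x')$ is a homothety of
ratio $\exp\int_\gamma\theta$.
It is defined on $D(x,r)$ as long as the radii of the images along $\gamma$ are at
most $r_1$.
Since $\tilde\delta$ is closed, the integral of $\delta$ is the same along all the
parallel paths.

Fix a minimal set $K$, and for $x\in K$ put $m(x,r)=m_{D(x)}(D(x,r))$.
Under the above condition on the radii, (\ref{eqn:m}) gives
\begin{equation}
\label{eqn:balls}
 m\bigl(x',\,r\,e^{\int_\gamma\theta}\bigr)=e^{Q\int_\gamma\delta}\,m(x,r).
\end{equation}
The measures have full support in $K$ and no atoms. So, by compactness,
\begin{equation}
\label{eqn:uniform}
 \inf_{x\in K}m(x,r)>0\quad\text{for each }r>0,\qquad
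 \lim_{r\to 0}\ \sup_{x\in K}m(x,r)=0 .
\end{equation}

Call a path in a leaf {\it descending} if $\delta$ has non-positive integral on each
of its initial segments.
Backward orbits of $\Phi$ and paths in $H$-orbits are descending.

\begin{lemma}
\label{lemma:descending}
There is $L>0$ such that $\int_\gamma\theta\leq L$ for every descending path $\gamma$
in $K$. Moreover, $\int_\gamma\theta\to-\infty$ uniformly as
$\int_\gamma\delta\to-\infty$.
\end{lemma}
\begin{proof}
Suppose that the integral of $\theta$ reaches $L$, and stop the path when it first does.
Then (\ref{eqn:balls}) gives $m(x',r_1)\leq m(x,r_1e^{-L})$.
For large $L$ this contradicts (\ref{eqn:uniform}).
So (\ref{eqn:balls}) applies to every descending path with $r=r_1e^{-L}$.
Its right side tends to zero uniformly as $\int_\gamma\delta\to-\infty$.
The second assertion now follows from the first part of (\ref{eqn:uniform}).
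\end{proof}

Put $r_0=r_1e^{-L}$.
Let $x\in K$, let $y\in D(x,r)$ with $r\leq r_0$, and let $y(s)$ be a descending path
starting at $y$.
For small $s$ there is a unique path $x(s)$ in the leaf of $x$, starting at $x$, such
that $y(s)\in D(x(s))$.
As long as it exists, it has the same $\delta$-integral as $y(s)$, so it is descending,
and
\begin{equation}
\label{eqn:shadow}
 y(s)\in D\bigl(x(s),\,r\,e^{\int_x^{x(s)}\theta}\bigr)\subset D(x(s),r_1).
\end{equation}
Hence it exists for all $s$. We call it the {\it shadow} of $y(s)$.
The integrals of $\theta$ along a path and along its shadow differ by a uniformly
bounded amount.

\begin{lemma}
\label{lemma:minimal}
$K=X$.
\end{lemma}
\begin{proof}
Since $K$ is a union of leaves, every point $y$ near $K$ lies in some $D(x,r)$ with
$x\in K$ and $r$ comparable to $\dist(y,K)$.
By Lemma \ref{lemma:descending} and (\ref{eqn:shadow}), there are an open
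neighborhood $U$ of $K$ and a constant $C$ with the following properties.
\begin{enumerate}
\item $\dist(\Phi^{-t}y,K)\to 0$ as $t\to+\infty$, uniformly for $y\in U$.
\item $\dist(yg,K)\leq C\dist(y,K)$ for all $y\in U$ and $g\in H$.
\end{enumerate}

Suppose that $K\neq X$, and take $y\notin K$ very close to $K$.
Apply the second property to $y$, and to $yg$ with $g^{-1}$.
It shows that the closure $\Sigma$ of $yH$ is a compact subset of $U\setminus K$.
The set
\begin{equation*}
 \Lambda=\bigcap_{s>0}\ \overline{\bigcup_{t\geq s}\Phi^t(\Sigma)}
\end{equation*}
is non-empty and compact. It is $G$-invariant because $H$ is normal.
By the first property, $\Phi^t(\Sigma)$ misses $U$ for large $t$.
So $\Lambda$ contains a minimal set $K'$ disjoint from $K$.

The set $K'$ has a neighborhood $U'$ with the same properties, and some
$\Phi^t(\Sigma)$ meets $U'$.
The backward orbit of a point in this intersection converges both to $K$ and to $K'$.
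This is a contradiction.
\end{proof}

Now apply Lemma \ref{lemma:descending} to a path in an $H$-orbit and to its reverse.
We get $|\int\theta|\leq L$ along all such paths.
Every path in $G$ from $e$ to $g$ is homotopic to the segment from $e$ to
$a_{\delta(g)}$ followed by a path in a coset of $H$.
So two paths in a leaf with the same initial point and the same $\delta$-integral have
$\theta$-integrals differing by at most $L$.

Put $u_t(x)=\int_x^{xa_{-t}}\theta$ for $t\geq 0$.
By the last observation, $u_t(xg)-u_t(x)$ is bounded for $g$ near $e$, uniformly in $t$.
Applying the same observation to the shadow of the backward orbit of $y$, we see that
$u_t(y)-u_t(x)$ is uniformly bounded for $y\in D(x,r_0)$.
Since $X$ is compact and connected, the oscillation of $u_t$ on $X$ is bounded
independently of $t$.

By (\ref{eqn:Jacobian}), the Jacobian of $\Phi^{-t}$ is $e^{cu_t+Qt}$, and its mean
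value is one. Hence $cu_t+Qt$ is uniformly bounded.
So $c\theta-Q\delta$ has bounded integrals along orbits of $\Phi$ and along paths in
$H$-orbits, and therefore along all paths in leaves.

By the Gottschalk--Hedlund theorem, a bounded continuous real cocycle over a minimal
action on a compact space is a continuous coboundary.
Thus there is a continuous function $u$ with
\begin{equation*}
 u(xg)-u(x)=\int_x^{xg}(c\theta-Q\delta).
\end{equation*}
By the second part of Lemma \ref{lemma:smooth}, $u$ is $C^\infty$ on a transversal.
By minimality it is $C^\infty$ everywhere.
The volume $e^{-u}\Omega$ is $G$-invariant, and Theorem \ref{thm:volume} is proved.

\subsection{Identification of the action}

We now prove Theorem \ref{thm:models}. So $G$ covers $P$ and $c\leq d$.
By Theorem \ref{thm:volume}, we can rescale the metric on $\nu$ so that $\Omega$ is
invariant. Then $\theta=\lambda\delta$ with $\lambda=d/c$, and $\Phi^{-t}$ contracts
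$\nu$ by the exact factor $e^{-\lambda t}$.

Let $R$ be the curvature of $\tilde\omega$.
For $Y\in\fg$ we have $i_YR=L_Y\tilde\omega+[Y,\tilde\omega]$.
Hence $\Ad(b)\,b^*\tilde\omega=\tilde\omega$ for all $b\in MA$.
In particular, $\tilde\omega$ and $R$ are invariant under $\Psi_t$.

\begin{prop}
If $i_YR=0$ for all $Y\in\fg$, then the action is conjugate to an affine model.
\end{prop}
\begin{proof}
The form $R$ is a section of $\Lambda^2\nu^*\otimes\fg$, and $\Psi_t$ contracts such
sections. So $R=0$.
Locally, $\tilde\omega=g^{-1}dg$ for a $G$-equivariant map $g$ from $X$ to $G$, which is
unique up to left translation.

Multiply lengths in $\nu$ by $e^{-\lambda\delta(g)}$. The new metric is constant along
plaques, so it descends to the local leaf space.
Measure the curvature tensor of this transverse metric at each point of $X$, after
normalizing by $\delta(g)=0$ at that point.
Its norm is a continuous function on $X$ which is multiplied by $e^{-2\lambda t}$ along
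the flow. So it vanishes, and the local leaf space has an isometric coordinate
$x\in\RR^c$.

The charts $(x,g)$ take values in $S$, and $G$ acts in them by right translations.
Their changes have the form
\begin{equation*}
 (x,g)\longmapsto\bigl(e^{-\lambda\delta(g_1)}Ox+v,\ g_1g\bigr),
 \qquad O\in O(c),\ v\in\RR^c,\ g_1\in G,
\end{equation*}
so they belong to $S\rtimes O(c)$.
This group preserves a complete Riemannian metric on the simply connected manifold $S$.
Since $X$ is compact, the developing map is a covering, and $X=\Gamma\bs S$.
\end{proof}

\begin{prop}
If $i_YR\neq 0$ for some $Y\in\fg$, then the action is conjugate to the action by right
translations on a compact quotient of $Spin_+(n,1)$.
\end{prop}
\begin{proof}
We are in case (B), so $c=d$ and $\lambda=1$.
Let $Y,Y'\in\fn$. By (\ref{eqn:local}) and the $N$-invariance of $i_{Y'}R$, we have
$YY'f=[Y,i_{Y'}R]$ at $g=e$. This is symmetric in $Y$ and $Y'$.
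By (F1), there is a non-zero $C^\infty$ bundle map $\tau:\nu\to\fn^-$ such that
\begin{equation*}
 R(Y,v)=[\tau(v),Y]\qquad(Y\in\fn,\ v\in TX).
\end{equation*}
It is $N$-invariant, and $\Ad(b)\,b^*\tau=\tau$ for $b\in MA$.

Consider the $\so$-valued one-form $\hat\omega=\tilde\omega+\tau$ and its curvature
$\hat R$. For $Y\in\fg$,
\begin{equation*}
 i_Y\hat R=i_YR+L_Y\tau+[Y,\tau]=0 .
\end{equation*}
So $\hat R$ is a $\Psi_t$-invariant section of $\Lambda^2\nu^*\otimes\so$.
On such sections $\Psi_t$ has norm at most $e^{-2t}e^{t}$. Therefore $\hat R=0$.

We claim that $\tau$ is invertible.
The coefficients of the characteristic polynomial of $\tau^*\tau$ are $G$-invariant
$C^\infty$ functions.
Their differentials are $\Phi^t$-invariant sections of $\nu^*$, and so they vanish.
Thus $\tau$ has constant positive rank, and $V(x)=\tau(\nu_x)$ defines a $C^\infty$ map
from $X$ to a Grassmannian of $\fn^-$.

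The map $V$ is $M$-equivariant and is constant along orbits of $AN$.
The bundle $E=\ker\tilde\omega$ is complementary to $T\cF$ and is $\Phi^t$-invariant, so
it is contracted by $\Phi^{-t}$. Hence $dV$ vanishes on $E$.
It follows that $dV$ vanishes on $[Y,v]$, for $Y\in\fn$ and any local section $v$ of $E$.
Now
\begin{equation*}
 \tilde\omega([Y,v])=-R(Y,v)=[Y,\tau(v)] .
\end{equation*}
By (F2), the rotation $Y\wedge W$ preserves $V(x)$ for all $Y\in\fn$ and $W\in V(x)$.
If $V(x)$ were a proper subspace, this would fail for non-zero $Y$ orthogonal to $V(x)$
and non-zero $W$. This proves the claim.

So $\hat\omega$ is an $\so$-valued parallelism satisfying the Maurer--Cartan equation,
and $\hat\omega(Y)=Y$ for $Y\in\fg$.
Since $X$ is compact, it is a quotient $\Gamma\bs Spin_+(n,1)$ on which $G$ acts by
right translations.
\end{proof}

These two propositions prove Theorem \ref{thm:models}.

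Finally, we prove Theorem \ref{thm:complex}.
A holomorphic action as in that theorem is transversely conformal and satisfies (B) with
$n=3$. So Theorems \ref{thm:volume} and \ref{thm:models} apply, and it only remains to
check that the conjugacy is holomorphic.

In the proof of Proposition \ref{prop:extension}, start from a complex linear extension
of $\omega$. The operators $\Psi_t$ preserve complex linearity, so $\tilde\omega$ is
complex linear.
In the affine case, the coordinate $g$ is therefore holomorphic.
The transverse coordinate $x$ is conformal, and it is holomorphic once we choose it to
preserve orientation.
In the other case, the forms $i_YR=L_Y\tilde\omega+[Y,\tilde\omega]$ are complex linear,
because the fields $Y$ are holomorphic. So $\tau$ is complex linear as well.
Hence $\hat\omega:TX\to\mathfrak{sl}(2,\CC)$ is complex linear, and the identification of
$X$ with $\Gamma\bs SL(2,\CC)$ is holomorphic. \qed

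\end{document}
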